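\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\title{Optimal regularity of conjugacies between\\ H\'enon-like Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the conjugacy between the Cantor sets of two strongly dissipative,
infinitely renormalisable H\'enon-like maps. For arbitrary stationary
combinatorics we show that the known upper bound on its H\"older exponent is
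the exact exponent, up to a logarithmic factor which generically cannot be
removed. We also show that the Hausdorff dimension of the Cantor set is
universal. When the two average Jacobians agree, the regularity depends on the
combinatorics. For period-doubling the conjugacy is always $C^{1+\beta}$, so
the average Jacobian is a complete smooth invariant. For certain types of large
period the conjugacy need not be $C^1$.
\end{abstract}

\section{Introduction}
\subsection{H\'enon Renormalisation and Rigidity}
De Carvalho, Lyubich and Martens~\cite{dCLM} developed a period-doubling
renormalisation theory for analytic maps
\[
F(x,y)=(f(x)-\varepsilon(x,y),x),
\]
where $f$ is unimodal and $\varepsilon$ is small. Hazard~\cite{H} extended it
to every stationary combinatorial type. An infinitely renormalisable map of
this kind has an invariant Cantor set $\OO$, which carries a marked point
$\tau$, the \emph{tip}, and a unique invariant probability measure $\mu$. Its
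\emph{average Jacobian} is $b=\exp\int\log|\det DF|\,d\mu$.

Throughout, $F$ and $\tilde F$ are strongly dissipative infinitely
renormalisable maps in the sense of~\cite{H}, of the same stationary type of
period $p$. Their Jacobians do not vanish, so $0<b,\tilde b<1$. We write
$h\colon\OO\to\tilde\OO$ for the conjugacy with $h(\tau)=\tilde\tau$. The
following is \cite[Theorem~10.1]{dCLM} for $p=2$, and
\cite[Theorem~6.9]{H} in general.\footnote{We number the results of~\cite{H}
as in the arXiv version. We state the theorem in the direction in which it is
proved there, from the smaller Jacobian to the larger.}

\begin{thm}[Non-rigidity]\label{thm:old}
If $b<\tilde b$, the H\"older exponent of $h$ is at most
$\frac12(1+\log\tilde b/\log b)$.
\end{thm}

This is an obstruction, and it gives no regularity. The problems at the end
of~\cite{dCLM} ask whether $h$ is always H\"older and how good it is when
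$b=\tilde b$ (see also~\cite{Nam}). They also record a question of Avila:
does the Hausdorff dimension of $\OO$ depend only on $b$? We answer these
three questions.

\begin{thm}[Optimal exponent]\label{thm:holder}
Let
\[
\alpha=\min\left\{1,\ \frac12\left(1+\frac{\log\tilde b}{\log b}\right)\right\},
\]
and write $r=|z-z'|$ for $z,z'\in\OO$.
\begin{enumerate}
\item[(i)] There is a $C$ such that
$|h(z)-h(z')|\le Cr^\alpha(1+|\log r|)^C$ for all $z\ne z'$. The map $h$ is
not H\"older with any exponent greater than $\alpha$.
\item[(ii)] Consider a continuous one-parameter family of maps $F$ in which
$b$ is not constant on any interval. For a residual set of parameters, and
every $\tilde F$ with $\tilde b\ne b$, there are $c>0$ and pairs with $r\to0$
such that $|h(z)-h(z')|\ge r^\alpha|\log r|^c$.
\end{enumerate}
\end{thm}

\begin{thm}[Universality of dimension]\label{thm:dim}
The Hausdorff and box dimensions of $\OO$ both equal the Hausdorff dimension
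of the Cantor set of the unimodal renormalisation fixed point of the same type.
\end{thm}

Theorem~\ref{thm:holder} leaves only a logarithmic loss when $b=\tilde b$.
This suggests that $b$ is the only obstruction to smoothness. That is true for
period-doubling and false in general.

\begin{thm}[Rigidity for period-doubling]\label{thm:rigid}
Let $p=2$. If $b=\tilde b$ then $h$ extends to a $C^{1+\beta}$ diffeomorphism
between neighbourhoods of $\OO$ and $\tilde\OO$, for some $\beta>0$.
\end{thm}

\begin{thm}[Non-rigidity with equal Jacobians]\label{thm:nonrigid}
For every sufficiently large $p$ there is a stationary type of period $p$ with
the following property. There are maps $F,\tilde F$ of this type, with equal
and arbitrarily small average Jacobians, for which $h$ does not extend to a
$C^1$ diffeomorphism between neighbourhoods of the Cantor sets.
\end{thm}

The reason for the difference is as follows. Let $\sigma$ be the universal
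scaling ratio. At depth $n$ near the tip, the direction of the Cantor set and
the strongly contracted direction make an angle of order $\sigma^n$. To match
both directions with a continuous derivative, the two sequences of
renormalisations must agree to within $\sigma^n$. Whether they do is decided by
the spectra of two transfer operators. For $p=2$ we bound these spectra using
Lanford's rigorous enclosure of the fixed point~\cite{Lan}; this is the only
computer-assisted input. We do not classify the types for which rigidity holds,
and we do not decide whether $h$ can fail to be Lipschitz when $b=\tilde b$.

The closest positive results are due to Lyubich and Martens~\cite{LM}. For
$p=2$ they proved that the conjugacy with the unimodal attractor is smooth on
sets of measure arbitrarily close to one, and that the dimension of the
\emph{measure} $\mu$ is universal. We borrow their idea of treating the first
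$O(\log n)$ heights of a piece of depth $n$ separately. The resonance behind
Theorem~\ref{thm:holder}(ii) is the one that produces unbounded geometry
in~\cite{dCLM,HLM}. In one dimension, the principle that the speed of
convergence of renormalisation determines smoothness is due to Pinto and
Rand~\cite{PR}. Rigidity of area-preserving period-doubling Cantor sets was
proved in~\cite{GJM}, and convergence of H\'enon renormalisation outside the
perturbative regime is treated in~\cite{Yang}.

The paper is organised as follows. Section~\ref{sect:unimodal} contains the
one-dimensional facts, and Section~\ref{sect:henon} puts the derivatives of the
scope maps in a normal form. In Section~\ref{sect:dist} we compute the distance
between any two points of $\OO$ up to a logarithmic factor. In
Section~\ref{sect:tip} we improve the rate of convergence of period-doubling
renormalisation by a change of coordinates. The four theorems are proved in
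Section~\ref{sect:app}, and the spectral estimates in the Appendix.

\subsection{Notations and Conventions}
Let $W=\{0,\dots,p-1\}$. We identify an infinite word $\omega=w_0w_1\ldots$
over $W$ with the $p$-adic integer $\sum w_kp^k$, and denote the shift by $S$.
The coordinate projections are $\pi_x,\pi_y$. The constants $C,c>0$ and
$\theta,\rho\in(0,1)$ may depend on the maps and may change from line to line.
We write $A\asymp B$ if $c\le A/B\le C$.

Suppose a sequence of functions is bounded in every $C^r$ and is $O(\kappa^n)$
in $C^0$. By interpolation it is $O(\kappa_1^n)$ in every $C^r$, for each
$\kappa_1>\kappa$. We therefore speak of exponential rates without naming the
norm. A sequence is \emph{negligible} if it is $O(\kappa^n)$ for some
$\kappa<\sigma$.

\section{Unimodal Maps}\label{sect:unimodal}
\subsection{The Presentation Function}
From now on $f$ is the unimodal renormalisation fixed point of the given type.
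We normalise it to be even with $f(0)=1$, so that
\[
f^p(\lambda x)=\lambda f(x),\qquad \sigma=|\lambda|<1.
\]
Let $I=[-1-\delta,1+\delta]$ with $\delta>0$ small. For $w\in W$ let
$\psi^w\colon I\to\operatorname{int}I$ be the inverse branch of
$\lambda^{-1}f^{p-1-w}$ with $\psi^w(1)=f^w(1)$. These maps form the
presentation function, with indices shifted by one from those of~\cite{H}. They
satisfy
\[
\psi^{p-1}(x)=\lambda x,\qquad \psi^0(f(x))=f(\lambda x).
\]
Hence $\psi^0$ fixes $1$ with multiplier $\lambda^2$. Let $\Lambda$ be its
linearising coordinate on $I$, so $\Lambda\circ\psi^0=\lambda^2\Lambda$. The
function $\Lambda\circ f$ is homogeneous of degree two under
$x\mapsto\lambda x$, so we may normalise $\Lambda(f(x))=x^2$.

We use the standard consequences of the real a priori bounds
\cite[Chapter~VI]{dMvS}. The compositions
$\psi^{w_0\ldots w_{n-1}}=\psi^{w_0}\circ\dots\circ\psi^{w_{n-1}}$ have bounded
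distortion in every $C^r$, and the total length of their images decays
exponentially in $n$. Their limit set $\KK$ is the postcritical Cantor set, and
the sets $\psi^w(\KK)$ are disjoint. We denote the invariant measure on $\KK$
by $\mu_*$.

\subsection{Two Transfer Operators}
Define
\[
Lg=\sum_{w\in W}g\circ\psi^w,\qquad
\LL v=\sum_{w\in W}\frac{v\circ\psi^w}{(\psi^w)'}.
\]
The first operator governs Jacobians. The second is a well-known form of the
derivative of renormalisation~\cite{CCR,JMS}. The next statement is proved in
the Appendix.

\begin{prop}\label{prop:spec}
Let $p=2$. Let $I_0\supset[\lambda,1]$ be an interval which is invariant under
$\psi^0,\psi^1$ and sufficiently close to $[\lambda,1]$. Then the spectra of
$L$ on $C^2(I_0)$ and of $\LL$ on $C^3(I_0)$ do not meet the annulus
$\{\sigma\le|\zeta|<1\}$.
\end{prop}

The opposite happens for the types with itinerary $RL^{p-2}$, that is, those
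for which $f(1),\dots,f^{p-2}(1)$ are all negative. These fixed points were
studied in~\cite{EEW}.

\begin{prop}\label{prop:slow}
For the type $RL^{p-2}$ with $p$ sufficiently large, there are $c>0$ and
$\sigma_1>\sigma$ such that for all $m$,
\[
\Bigl|\sum_{i<p^m}f^i(1)-p^m\int x\,d\mu_*\Bigr|\ge c\,\sigma_1^m.
\]
\end{prop}

\begin{proof}
By the complex a priori bounds~\cite{LvS,LY}, the fixed points are
quadratic-like with moduli bounded below independently of $p$. They therefore
form a precompact family. Their straightenings tend to $z^2-2$, so every limit
as $p\to\infty$ is hybrid equivalent to $z^2-2$, by continuity of
straightening~\cite{DH}. For such a limit, $-1$ is a repelling fixed point, and
the left inverse branch $\chi$ of $f$ attracts $[-1,1)$ to it. The central
interval $[-\sigma,\sigma]$ does not contain the positive fixed point of $f$,
so it stays a definite distance from $1$. Hence, on $[-\sigma,\sigma]$ and with
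constants independent of $p$,
\[
\chi'\ge c,\qquad 0<(\chi^i)'\le C\theta^i,\qquad |(\chi^i)''|\le C\theta^i.
\]
The branches are $\psi^{p-1-i}(u)=\chi^i(\lambda u)$ for $i\le p-2$, and
$\psi^0(u)=-\chi^{p-1}(\lambda u)$. In particular
$\sigma^2=(\psi^0)'(1)\le C\sigma\theta^{p-1}$, so $\sigma\to0$.

Let $k=g'$ satisfy $k>0$ and $|k'|\le k$ on $[-1,1]$, so that
$\max k\le e^2\min k$. Then $(Lg)'=\lambda k_1$, where
\[
k_1(u)=\sum_{i=0}^{p-2}(\chi^i)'(\lambda u)\,k(\chi^i(\lambda u))
-(\chi^{p-1})'(\lambda u)\,k(-\chi^{p-1}(\lambda u)).
\]
For large $p$ we obtain $k_1\ge(1+c/2)\min k$ and
$|k_1'|\le C\sigma\min k\le k_1$, so the argument can be repeated. Starting
from $g(x)=x$, we find that $(L^mg)'$ has constant sign and modulus at least
$\sigma_1^m$, where $\sigma_1=(1+c/2)\sigma$. The quantity to be estimated is
$|\int(L^mg(1)-L^mg(x))\,d\mu_*|$, which is therefore at least
$\sigma_1^m\int(1-x)\,d\mu_*$.
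\end{proof}

\section{H\'enon-like Maps}\label{sect:henon}
\subsection{Towers}
Let $F_*(x,y)=(f(x),x)$ and $\Psi_*(x,y)=(\psi^0(x),\lambda y)$. Both map
$Q=I\times I'$ into its interior, where $I'$ is slightly larger than $I$. We
use the following results of \cite[Section~3]{H}.
\begin{itemize}
\item The renormalisations $F_n=(\phi_n,\pi_x)$ and the scope maps $\Psi_n$
satisfy $F_n^p\circ\Psi_n=\Psi_n\circ F_{n+1}$, and $\pi_y\Psi_n$ is an affine
function of $y$.
\item They converge exponentially to $F_*$ and $\Psi_*$ on a complex
neighbourhood of $Q$. The fixed point $F_*$ is hyperbolic, with a stable
manifold of codimension one.
\item Put $\Psi_n^w=F_n^w\circ\Psi_n$. The Cantor set $\OO_n$ of $F_n$ consists
of the points
$z_n(\omega)=\lim_k\Psi_n^{w_0}\circ\dots\circ\Psi_{n+k}^{w_k}(Q)$. One has
$F_n(z_n(\omega))=z_n(\omega+1)$, and the tip is $\tau_n=z_n(0)$.
\end{itemize}
We call $n$ the \emph{height}. Note that $h(z_0(\omega))=\tilde z_0(\omega)$.
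Since we shall change coordinates, we isolate the properties that we need.

\begin{defn}
A \emph{tower} with average Jacobian $b\in(0,1)$ is a sequence of smooth
embeddings $F_n,\Psi_n\colon Q\to Q$ with the following properties.
\begin{enumerate}
\item[(T1)] $F_n=(\phi_n,\pi_x)$, $\Psi_n=(\xi_n,\lambda\pi_y)$ and
$F_n^p\circ\Psi_n=\Psi_n\circ F_{n+1}$.
\item[(T2)] $J_n:=\det DF_n=-\partial_y\phi_n=\pm\eta_ne^{G_n}$, where
$\eta_n=b^{p^n}$ and the sign does not depend on $n$.
\item[(T3)] $\phi_n,\xi_n,G_n$ are bounded in every $C^r$ and converge
exponentially to $f(x)$, $\psi^0(x)$ and a universal function $G_*(x)$.
\end{enumerate}
The tower is \emph{fast} if the three errors in (T3) are negligible.
\end{defn}

We may discard the first $N$ heights whenever convenient. Indeed, $\OO$ is a
finite disjoint union of images of $\OO_N$ under local diffeomorphisms, and
replacing $b,\tilde b$ by their $p^N$-th powers does not change $\alpha$.

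Long compositions of the maps $\Psi_*^w=F_*^w\circ\Psi_*$ are contractions,
hence so are those of any tower. It follows that
$z_n(\omega)-z_*(\omega)=O(\rho^n)$ uniformly in $\omega$, where
$z_*=(x_*,y_*)$ is the coding for $F_*$. For a fast tower this difference is
negligible. Taking determinants in (T1) gives
\begin{equation}\label{eq:G}
G_{n+1}=\sum_{w\in W}G_n\circ\Psi_n^w+\log|\det D\Psi_n|
-\log|\det D\Psi_n|\circ F_{n+1}.
\end{equation}

\begin{prop}
After affine changes of coordinates, and after discarding finitely many
heights, the renormalisations of $F$ form a tower. In a continuous family the
constants are locally uniform.
\end{prop}

\begin{proof}
Let $\lambda_n$ be the slope of $\pi_y\Psi_n$. At height $n$ apply the same
affine change to both coordinates, moving $\pi_y\tau_n$ to $0$ and dividing by
$\prod_{k\ge n}(\lambda_k/\lambda)$. These changes tend exponentially to the
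identity and give (T1).

It remains to treat $G_n$, whose convergence is the universality theorem
of~\cite{dCLM,H}. We also need its derivatives. For $N$ large, the sum over
words of length $N$ of the $C^r$ norms of the derivatives of the composed maps
$\Psi_*^w$ is small, because the total length of the corresponding intervals is
small. The same then holds at all large heights. So $N$ steps of~\eqref{eq:G}
contract $C^r$ modulo constants. Modulo constants, $G_n$ is thus bounded in
every $C^r$ and converges exponentially to the fixed point of the limiting
recursion, which is a function of $x$ alone. The constants are fixed by
$\int G_n\,d\mu_n=0$, which follows from~\eqref{eq:G} and the definition of $b$.
\end{proof}

\subsection{Derivatives of Scope Maps}
\begin{lem}\label{lem:N}
In any tower,
\[
D\Psi_n^w=N_n^w\,\diag(1,\eta_n^{\,w}),\qquad
N_n^w=\mat{a}{\eta_nt}{a'}{s}.
\]
The functions $a,a',s,t$ are bounded in every $C^r$. They converge
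exponentially, with negligible errors if the tower is fast, to functions of $x$
which depend only on $w$ and the sign in (T2). The limit of $a$ is $(\psi^w)'$,
and the limit of $s$ does not vanish. Moreover:
\begin{enumerate}
\item[(i)] if $w=0$, then $a'=0$, $s=\lambda$, and the limit of $t$ does not
vanish;
\item[(ii)] if $w>0$, then the limit of $a'$ is $(\psi^{w-1})'$;
\item[(iii)] if $w=p-1$, then $a=\lambda$, $t=0$, and the limit of $|s|$ at
$x=0$ is $\sigma^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\Psi_n^w=(\xi^w,\xi^{w-1})$ with $\xi^{-1}=\lambda y$. The second
coordinate of the conjugacy equation in (T1) says that $\xi^{p-1}=\lambda x$.
So $\varphi_w=\pi_xF_n^{p-1-w}$ satisfies $\varphi_w\circ\Psi_n^w=\lambda x$,
and $\partial_x\varphi_w$ is bounded away from zero on $\Psi_n^w(Q)$ for large
$n$. For $w\le p-2$ we have
$\partial_y\varphi_w=-J_n\cdot\partial_x\varphi_{w+1}\circ F_n$. Therefore
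\[
\partial_y\xi^w=\left(J_n\,
\frac{\partial_x\varphi_{w+1}\circ F_n}{\partial_x\varphi_w}\right)
\circ\Psi_n^w\cdot\partial_y\xi^{w-1}.
\]
By induction, $\eta_n^{-w-1}\partial_y\xi^w$ converges, at the rate in (T3), to
a nowhere vanishing function of $x$. This gives everything except the last
assertion. For that, take determinants in
$F_n\circ\Psi_n^{p-1}=\Psi_n\circ F_{n+1}$. In the limit,
$e^{G_*(\lambda x)}|s(x)|=(\psi^0)'(f(x))\,e^{G_*(x)}$. Now put $x=0$.
\end{proof}

Let $\Psi_{m,n}=\Psi_m\circ\dots\circ\Psi_{n-1}$. Multiplying the triangular
matrices in (i) gives
\begin{equation}\label{eq:tilt}
D\Psi_{m,n}=\mat{U}{V}{0}{\lambda^{n-m}},\quad U\asymp\sigma^{2(n-m)},\quad
V=\lambda^{n-m-1}\bigl(\eta_mt+O(\eta_{m+1})\bigr),
\end{equation}
where $t$ is the entry of $N_m^0$.

\section{Asymptotics of Distances}\label{sect:dist}
Fix a tower and two words $\omega\ne\omega'$ with exactly $n$ common initial
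letters $w_0,\dots,w_{n-1}$. We may assume that $n$ is large, since the
remaining pairs of points are a definite distance apart. For $k\le n$ let
\[
Z_k=(X_k,Y_k)=z_k(S^k\omega)-z_k(S^k\omega'),
\]
and define $X_k^*,Y_k^*$ in the same way using $z_*$. Then
\begin{equation}\label{eq:chord}
Z_k=M_kZ_{k+1},\qquad M_k=N_k\,\diag(1,\eta_k^{\,w_k}),
\end{equation}
where $N_k$ is the mean of $N_k^{w_k}$ over the segment joining the two points
at height $k+1$. After discarding finitely many heights we have
$|\det N_k|\asymp1$. The sets $\psi^w(\KK)$ are disjoint and
$y_*(\omega)=x_*(\omega-1)$, so
\begin{equation}\label{eq:sep}
|X_n|\asymp|Y_n|\asymp1,\qquad |X_k^*|\ge c^n.
\end{equation}

\begin{lem}\label{lem:factor}
Let $m\le n$ and $T=\sum_{k<m}w_kp^k$. Then
\[
M_0\cdots M_{m-1}=P\,\diag(1,b^T),\qquad \|P\|,\ \|P^{-1}\|\le C^m.
\]
\end{lem}

\begin{proof}
We use induction on $m$. We have
\[
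\diag(1,b^T)\,N_m=\mat{a}{\eta_mb^{-T}t}{b^Ta'}{s}\diag(1,b^T).
\]
Since $T<p^m$, the new matrix is bounded, and it has the same determinant as
$N_m$. The factor $\diag(1,\eta_m^{\,w_m})$ then replaces $T$ by $T+w_mp^m$.
\end{proof}

Let $K$ be a large constant, and let $m$ be the least integer with
$p^m\ge Kn$. Let $T$ be as in the Lemma. Let $j$ be the first index in $[m,n)$
with $w_j\ne0$, or $j=n$ if there is none. Put $\ell=|X_j^*|$. These quantities
depend on the words and on $K$, but not on the tower.

\begin{thm}\label{thm:dist}
For each sufficiently large $K$ there is a $C$ such that
\[
n^{-C}\le\frac{|z_0(\omega)-z_0(\omega')|}{\ell\,\sigma^j(\sigma^j+b^T)}\le n^C,
\qquad
n^{-C}\le\frac{|x_*(\omega)-x_*(\omega')|}{\ell\,\sigma^{2j}}\le n^C.
\]
In particular $c^n\le|z_0(\omega)-z_0(\omega')|\le C\theta^n$.
\end{thm}

\begin{proof}
For $m\le k<n$, equation~\eqref{eq:chord} gives $X_k=a_kX_{k+1}+O(\eta_k)$.
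Also $X_k^*=a_k^*X_{k+1}^*$, with $a_k/a_k^*=1+O(\rho^k)$. By~\eqref{eq:sep},
the ratios $r_k=X_k/X_k^*$ satisfy
\[
r_k=(1+O(\rho^k))\,r_{k+1}+O(\eta_kc^{-n}),\qquad r_n=1+O(\rho^n).
\]
Since $\eta_m\le b^{Kn}$, the sum of the errors tends to zero once $b^K<c$.
Thus $r_k\asymp1$ for $m\le k\le n$.

If $j<n$, Lemma~\ref{lem:N}(ii) gives $Y_j=a'X_{j+1}+O(\eta_j)$ with
$|a'|\asymp1$. Hence $|Y_j|\asymp\ell$. For $j=n$ this holds
by~\eqref{eq:sep}. The letters $w_m,\dots,w_{j-1}$ are zero, so
\[
|X_m|\asymp|X_m^*|\asymp\sigma^{2(j-m)}\ell,\qquad
|Y_m|\asymp\sigma^{j-m}\ell.
\]
By Lemma~\ref{lem:factor}, $|Z_0|$ equals $|X_m|+b^T|Y_m|$ up to a factor
$C^m$. Similarly $|X_0^*|$ equals $|X_m^*|$ up to a factor $C^m$. As
$m=O(\log n)$, both estimates follow.
\end{proof}

\section{Asymptotics around the Tip}\label{sect:tip}
We now show that every period-doubling tower can be made fast. There are two
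error terms of size exactly $\sigma^n$, and both come from changes of
coordinates. The first Lemma is a form of the convergence of rescaled scope
maps found in~\cite{dCLM} and \cite[Section~5]{H}.

\begin{lem}\label{lem:lin}
In any tower there are functions $\Lambda_n$, bounded in every $C^r$ and
converging exponentially to $\Lambda(x)$, such that
$\Lambda_n\circ\Psi_n=\lambda^2\Lambda_{n+1}$.
\end{lem}

\begin{proof}
The functions $g_n=\lambda^{-2n}\pi_x\Psi_{0,n}$ satisfy the required relation.
So do $\lambda^{-2n}$, $\lambda^{-n}y$ and $y^2$. We have
\[
\partial_xg_n=\prod_{k<n}\lambda^{-2}\,\partial_x\xi_k\circ\Psi_{k+1,n}.
\]
The factors with $k\le n/2$ are exponentially close to the constants
$\lambda^{-2}\partial_x\xi_k(\tau_{k+1})$, whose product converges
exponentially. The other factors are exponentially close to those for $\Psi_*$.
So $\partial_xg_n$ is bounded in every $C^r$ and converges exponentially to a
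non-zero multiple of $\Lambda'$. Since $\partial_y\xi_n=O(\eta_n)$,
differentiating the relation gives
\[
\partial_y^2g_{n+1}=\partial_y^2g_n\circ\Psi_n+O(\eta_n),\qquad
\partial_yg_{n+1}(\tau_{n+1})=\lambda^{-1}\partial_yg_n(\tau_n)+O(\eta_n).
\]
Hence $\partial_y^2g_n$ is bounded in every $C^r$ and converges exponentially
to a constant. Also $\partial_yg_n(\tau_n)$ is a constant times $\lambda^{-n}$,
up to $O(\eta_n)$, and $g_n(\tau_n)=\lambda^{-2n}g_0(\tau_0)$. Subtract from
$g_n$ suitable multiples of $\lambda^{-2n}$, $\lambda^{-n}y$ and $y^2$, and
rescale.
\end{proof}

\begin{lem}\label{lem:change}
For $A,B\in\mathbb R$ let
\[
\zeta_n=y+\lambda^n\bigl(Ay^2+B(\Lambda_n-y^2)\bigr),\qquad
H_n=(\zeta_n\circ F_n,\ \zeta_n).
\]
For large $n$, and on a slightly smaller rectangle, the maps $H_nF_nH_n^{-1}$
and $H_n\Psi_nH_{n+1}^{-1}$ form a tower with the same $\eta_n$. Up to
negligible terms, $\phi_n$ changes by $A\lambda^n(f(x)^2-x^2f'(x))$. If $A=0$
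then, up to negligible terms, $G_n$ changes by $2B\lambda^n(y-x)$.
\end{lem}

\begin{proof}
We have $H_n=\mathrm{id}+O(\sigma^n)$ in every $C^r$. The identities
$\pi_yH_n\circ F_n=\pi_xH_n$ and $\zeta_n\circ\Psi_n=\lambda\zeta_{n+1}$ give
(T1). The new function $\hat G_n$ satisfies
\[
\hat G_n\circ H_n=G_n+\log\det DH_n\circ F_n-\log\det DH_n,
\]
so (T2) and (T3) hold as well. Since $\Lambda(f(x))=x^2$, we have
$\pi_xH_n=x+A\lambda^nx^2$ up to negligible terms. This gives the change in
$\phi_n$. If $A=0$, then $\log\det DH_n=-2B\lambda^ny$ and
$G_n\circ H_n^{-1}=G_n$ up to negligible terms, because $G_*$ does not depend
on $y$. This gives the change in $G_n$.
\end{proof}

\begin{prop}\label{prop:fast}
If $p=2$, two changes of coordinates as in Lemma~\ref{lem:change} turn any
tower into a fast tower.
\end{prop}

\begin{proof}
We use the following fact several times. Suppose that $u_{n+1}=Tu_n+e_n$ in a
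Banach space, that $u_n\to0$ exponentially, and that $e_n=O(r^n)$ with $r<1$.
Suppose the spectrum of $T$ lies in $\{|\zeta|\le r_0\}\cup\{|\zeta|\ge1\}$ with
$r_0<1$. Then $u_n=O(r_1^n)$ for every $r_1>\max(r,r_0)$. To see this, sum the
recursion forwards on the first spectral subspace and backwards on the second.

\emph{The unimodal part.} Let $f_n=\phi_n(\cdot,0)$. Since
$\pi_x\Psi_n^1=\lambda x$, property (T1) gives
$f_{n+1}(x)=\lambda^{-1}f_n(f_n(\lambda x))+O(\eta_n)$. So $u_n=f_n-f$ satisfies
\[
u_{n+1}(x)=\lambda^{-1}\bigl[u_n(f(\lambda x))+f'(f(\lambda x))\,u_n(\lambda x)\bigr]+e_n(x).
\]
If $r<1$ is the exponential rate of $u_n$, then $e_n$ has rate at most $r^2$.
Split $u_n$ into even and odd parts, $u_n=v_n\circ f-f'q_n$, where $q_n$ is even
and $v_n$ is defined on $f(I)$. Both sequences are bounded in every $C^r$.
Using $f'(x)=f'(f(\lambda x))f'(\lambda x)$, we obtain
\begin{equation}\label{eq:qv}
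q_{n+1}(x)=\lambda^{-1}q_n(\lambda x)+e_n',\qquad
v_{n+1}=\LL v_n-\lambda^{-1}(f'q_n)\circ\psi^0+e_n'',
\end{equation}
with errors of rate at most $r^2$.

On even $C^4$ functions, the first operator has eigenvalue $\lambda^{-1}$ on
constants, eigenvalue $\lambda$ on $x^2$, and spectral radius $\sigma^3$ on
functions vanishing to fourth order at $0$. With Proposition~\ref{prop:spec}
this gives $r\le\max(\sigma,r^2)$, that is, $r\le\sigma$. So the errors are
negligible, and $q_n=A_0\lambda^nx^2$ up to negligible terms, for some $A_0$.

Apply Lemma~\ref{lem:change} with $(A,B)=(-A_0,0)$. In the new tower $q_n$ is
negligible. By~\eqref{eq:qv} and Proposition~\ref{prop:spec}, so is $v_n$.
Thus $\phi_n-f$ is negligible. So is $\xi_n-\psi^0$, since
$\phi_n(\xi_n,\lambda y)=\lambda x$.

\emph{The Jacobian.} Now put $u_n=G_n-G_*$. By~\eqref{eq:G}, up to negligible
terms,
\[
u_{n+1}(x,y)=u_n(\psi^0(x),\lambda y)+u_n(\lambda x,\psi^0(x)),
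\]
and hence $\partial_yu_{n+1}=\lambda\,\partial_yu_n\circ\Psi_*$. On $C^1(Q)$ the
last operator has eigenvalue $\lambda$ on constants, and spectral radius
$\sigma^2$ on functions vanishing at $(1,0)$. So $\partial_yu_n=B_0\lambda^n$ up
to negligible terms, for some $B_0$.

Apply Lemma~\ref{lem:change} with $(A,B)=(0,-B_0/2)$. This keeps $\phi_n-f$ and
$\xi_n-\psi^0$ negligible, and makes $\partial_yu_n$ negligible. Then
$g_n=u_n(\cdot,0)$ satisfies $g_{n+1}=Lg_n$ up to negligible terms. By
Proposition~\ref{prop:spec}, $g_n$ is negligible on $I_0=[f(1+\delta),1+\delta]$.
Both branches map $I$ into $I_0$, so $g_n$ is negligible on $I$.
\end{proof}

\section{Four Applications}\label{sect:app}
\subsection{The Optimal H\"older Exponent}
\begin{proof}[Proof of Theorem~\ref{thm:holder}]
Let $\gamma=\min(1,\log\tilde b/\log b)$, so that $2\alpha=1+\gamma$.

(i) Apply Theorem~\ref{thm:dist} to both towers with the same $K$. Put
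$u=\sigma^j$ and $U=\max(\sigma^j,b^T)$, so that $u\le U\le1$. Then
$\max(\sigma^j,\tilde b^T)\le U^\gamma$, and
\[
uU^\gamma\le u^\alpha U^{1-\alpha+\gamma}=(uU)^\alpha.
\]
Also $\ell\le C\ell^\alpha$. Hence $|h(z)-h(z')|\le n^Cr^\alpha$, and
$n\le C(1+|\log r|)$.

For sharpness take $\omega=T$ and $\omega'=T+p^n$, where
$T=\lceil n\log\sigma/\log b\rceil$. For large $K$ we have $T<p^m$, so $j=n$ and
$\ell\asymp1$. Up to powers of $n$, the two distances are $\sigma^{2n}$ and
$\sigma^{(1+\gamma)n}$. So no exponent greater than $\alpha$ is possible.

(ii) Now let $m<n$ be arbitrary large integers, let $l=n-m$, and let
$k\in\{1,2\}$. Take $\omega=p^m$ and $\omega'=p^m+kp^n$. At height $m$ the
corresponding points are the images under $F_m$ of $\Psi_{m,n}(\tau_n)$ and
$\Psi_{m,n}(F_n^k\tau_n)$. Let $(X,Y)$ be the second image minus the first.

The vector $F_n^k\tau_n-\tau_n$ tends to $(f^k(1)-1,f^{k-1}(1))$. Its first
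coordinate is negative, and its second has opposite signs for $k=1$ and $k=2$.
As $\pi_yF_m=\pi_x$, formula~\eqref{eq:tilt} gives
\begin{equation}\label{eq:res}
Y=-c_1\sigma^{2l}+c_2\eta_m\sigma^l,\qquad |X|\le C(|Y|+\eta_m\sigma^l),
\end{equation}
where $c_1\asymp|c_2|\asymp1$ and the sign of $c_2$ can be chosen by choosing
$k$. Applying~\eqref{eq:tilt} to $\Psi_{0,m}$ gives
\begin{equation}\label{eq:res2}
\sigma^m|Y|\le r\le C(\sigma^{2m}|X|+\sigma^m|Y|).
\end{equation}

Every parameter interval contains maps with average Jacobians $b_1<b_2$. For
large $m$ choose $l$ with $b_1^{p^m}\ll\sigma^l\ll b_2^{p^m}$, and choose $k$ so
that $c_2>0$. Then $Y$ changes sign on the interval, so it vanishes somewhere.
Hence, for each $m_0$, the parameters at which $|Y|<\sigma^{m+2l}$ for some
$m\ge m_0$ and some $l,k$ form an open dense set.

Take a parameter in all these sets. Along a sequence of pairs with $m\to\infty$,
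\eqref{eq:res} and~\eqref{eq:res2} give $\eta_m\asymp\sigma^l$ and
$r\le C\sigma^{2n}$. If $\tilde b\ne b$, then $\tilde\eta_m/\eta_m$ tends to $0$
or $\infty$. So there is no cancellation in~\eqref{eq:res} for $\tilde F$, and
$|\tilde Y|\asymp\sigma^{(1+\gamma)l}$. Therefore
\[
|h(z)-h(z')|\ge c\,\sigma^{m+(1+\gamma)l}\ge c\,r^\alpha\sigma^{-\gamma m}.
\]
Finally $p^m\asymp n\asymp|\log r|$, so $\sigma^{-\gamma m}$ is at least a
positive power of $|\log r|$.
\end{proof}

\subsection{Universality of Dimension}
\begin{proof}[Proof of Theorem~\ref{thm:dim}]
By Theorem~\ref{thm:dist}, the map $z_0(\omega)\mapsto x_*(\omega)$ from $\OO$
onto $\KK$ is H\"older with every exponent less than $1$. So
$\dim_H\OO\ge\dim_H\KK$.

Let $s>\dim_H\KK$. By Bowen's formula,
$\sum|\psi^{w_0\ldots w_{k-1}}(I)|^s\le C\theta^k$, where the sum is over all
words of length $k$. Consider a cylinder of $\OO$ of depth $n$. Any two of its
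points are joined by at most two pairs with exactly $n$ common initial letters.
By Theorem~\ref{thm:dist} its diameter is therefore at most
$n^C\sigma^j|\psi^{w_j\ldots w_{n-1}}(I)|$. There are $p^m=O(n)$ choices for the
first $m$ letters. So the sum of the $s$-th powers of the diameters at depth
$n$ is at most
\[
n^C\sum_{j\le n}\sigma^{js}\theta^{n-j},
\]
which decays exponentially. Thus $\Sigma=\sum\diam^s$, taken over cylinders of
all depths, is finite. For small $r$, the set $\OO$ is covered by the cylinders
of diameter at most $r$ whose parent has diameter greater than $r$. There are
at most $p\Sigma r^{-s}$ of these. So the upper box dimension of $\OO$ is at
most $s$.
\end{proof}

\subsection{Rigidity for Period-Doubling}
When $p=2$ the Jacobians $J_n$ are positive for $n\ge1$. So
Theorem~\ref{thm:rigid} follows from Proposition~\ref{prop:fast} and the next
statement, which holds for every $p$.

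\begin{prop}
The conjugacy between two fast towers with the same $b$ and the same sign in
(T2) extends to a $C^{1+\beta}$ diffeomorphism between neighbourhoods of their
Cantor sets.
\end{prop}

\begin{proof}
Choose $\kappa<\sigma$ so that all the negligible errors are $O(\kappa^k)$. Fix
$\omega,\omega'$ and let $M_k,\tilde M_k$ be as in~\eqref{eq:chord}. We allow
$\omega=\omega'$, in which case $n=\infty$ and these matrices are derivatives.
At height $k$ we give a matrix the coordinates $(e_1,e_2,e_3,e_4)$ defined by
\[
E=\mat{e_1}{\eta_ke_4}{e_3}{e_2},
\]
and the norm $\max|e_i|$. Let $\cA_kE=\tilde M_kEM_k^{-1}$, regarded as a
linear map from height $k+1$ to height $k$.

\emph{Step 1: growth of products.} Write $w=w_k$. Conjugation by
$\diag(1,\eta_k^{\,w})$ sends the coordinates $(e_i)$ at height $k+1$ to
$(e_1,e_2,\eta_k^{\,w}e_3,\eta_k^{\,p-1-w}e_4)$ at height $k$. The matrix $N_k$
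has coordinates $(a,s,a',t)$, and $N_k^{-1}$ has coordinates
$(s,a,-a',-t)/\det N_k$. In these coordinates matrix multiplication is
polynomial in the coordinates and in $\eta_k$. So $\cA_k$ is a smooth function
of $\eta_k$ and of the coordinates of $N_k$ and $\tilde N_k$. Lemma~\ref{lem:N}
now gives
\[
\cA_k\Id=\Id+O(\kappa^k),\qquad \cA_k=\cA_k^*+O(\kappa^k),
\]
where $\cA_k^*$ is obtained by putting $\eta_k=0$ and using the limit values of
$a,a',s,t$, averaged over the corresponding segment for $F_*$. A direct
computation shows that $\cA_k^*$ fixes $e_1$ and $e_2$, and acts by
\[
e_3\mapsto\frac{a'}{a}(e_1-e_2)+\mathbf 1_{w=0}\,\frac sa\,e_3,\qquad
e_4\mapsto\frac ts(e_2-e_1)+\mathbf 1_{w=p-1}\,\frac as\,e_4.
\]
So $e_3$ is amplified only along a run of letters $0$, and $e_4$ only along a
run of letters $p-1$. Along a run of the first kind the $x$-coordinates
approach $1$ exponentially, and there $|s/a|=\sigma^{-1}$. Along a run of the
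second kind they approach $0$ exponentially, and there $|a/s|=\sigma^{-1}$ by
Lemma~\ref{lem:N}(iii). Hence any product of $l$ consecutive operators
$\cA_k^*$ has norm at most $C\sigma^{-l}$. The errors $O(\kappa^k)$ are
summable, so the discrete Gronwall inequality gives
\begin{equation}\label{eq:growth}
\|\cA_0\cdots\cA_{k-1}\|\le C\sigma^{-k}.
\end{equation}

\emph{Step 2: the derivative.} For large finite $n$ put
$E_n=\diag(\tilde X_n/X_n,\tilde Y_n/Y_n)$. By~\eqref{eq:sep},
$E_n=\Id+O(\kappa^n)$. The matrix $A(\omega,\omega')=\cA_0\cdots\cA_{n-1}E_n$
satisfies
\[
h(z)-h(z')=A(\omega,\omega')(z-z'),\qquad z=z_0(\omega),\quad z'=z_0(\omega').
\]
Telescoping gives
\[
A(\omega,\omega')=\Id+\sum_{k<n}\cA_0\cdots\cA_{k-1}(\cA_k\Id-\Id)
+\cA_0\cdots\cA_{n-1}(E_n-\Id).
\]
By~\eqref{eq:growth} the $k$-th term is $O((\kappa/\sigma)^k)$. For
$\omega=\omega'$ we define $A(\omega)$ by the corresponding infinite series.

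Compare the two series. The segment at height $k+1$ has length
$O(\theta^{n-k})$, so the two operators $\cA_k$ differ by $O(\theta^{n-k})$. The
sums of the terms with $k\le\epsilon n$ therefore differ by
$O(C^{\epsilon n}\theta^{(1-\epsilon)n})$. The remaining terms contribute
$O((\kappa/\sigma)^{\epsilon n})$. For small $\epsilon$ both bounds are
exponentially small in $n$. Since $|z-z'|\ge c^n$ by Theorem~\ref{thm:dist},
there is a $\beta>0$ with
\[
\|A(\omega,\omega')-A(\omega)\|\le C|z-z'|^\beta.
\]
The same holds with $A(\omega')$ in place of $A(\omega)$. By Whitney's
extension theorem \cite[Chapter~VI]{St}, $h$ has a $C^{1+\beta}$ extension with
derivative $A(\omega)$ at $z_0(\omega)$.

Finally, $A(\omega)=\lim_k\tilde M_0\cdots\tilde M_k(M_0\cdots M_k)^{-1}$.
Exchanging the towers shows that the inverses converge too, so $A(\omega)$ is
invertible. As $h$ is injective on the compact set $\OO$, the extension is a
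diffeomorphism near $\OO$.
\end{proof}

\subsection{Failure of Rigidity with Equal Jacobians}
To a tower we associate the convergent sequence
\[
\Theta_m=G_m(\tau_m)-\log|\partial_x\phi_m(\tau_m)|
-\sum_{k\ge m}\log\bigl(\lambda^{-2}\partial_x\xi_k(\tau_{k+1})\bigr).
\]

\begin{lem}\label{lem:obstruction}
Suppose that $F$ and $\tilde F$ preserve orientation, that $b=\tilde b$, and
that $h$ extends to a $C^1$ diffeomorphism. Then
$\tilde\Theta_m-\Theta_m=O(\sigma^m)$.
\end{lem}

\begin{proof}
Let $A$ be the derivative of the extension. We first check that
$A(Fz)\,DF(z)=D\tilde F(hz)\,A(z)$ on $\OO$. Consider the lines through $z$
which are limits of lines joining two distinct points of $\OO$ tending to $z$.
This family is closed and $DF$-invariant. If there were only one such line at
every point, we would have a continuous invariant line field on $\OO$, and none
exists \cite[Theorem~6.5]{H}. So there are two such lines at each point of some
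orbit. At these points the derivative of a $C^1$ map is determined by its
restriction to $\OO$, and the relation follows. Orbits are dense, so it holds
on all of $\OO$.

Let $A_m=(D\tilde\Psi_{0,m})^{-1}A\,D\Psi_{0,m}$, a function on $\OO_m$.
By~\eqref{eq:tilt} its entries satisfy $A_{21}=O(\sigma^m)$ and $A_{22}=O(1)$,
and $|\det A_m|\asymp1$. Denote the entries at $F_mz$ by primes, and drop the
index $m$. The relation $A_m(F_mz)\,DF_m=D\tilde F_m\,A_m(z)$ reads
\begin{align*}
A_{12}&=-JA_{21}', &
A_{11}&=A_{22}'+A_{21}'\,\partial_x\phi,\\
JA_{11}'&=\tilde JA_{22}-A_{12}\,\partial_x\tilde\phi, &
A_{11}'\,\partial_x\phi+A_{12}'&=A_{11}\,\partial_x\tilde\phi-\tilde JA_{21}.
\end{align*}
The first line gives $A_{12}=O(\eta_m\sigma^m)$ and $A_{11}=O(1)$ on $\OO_m$.
Hence $|A_{11}|\asymp|A_{22}|\asymp1$. At $z=\tau_m$, where
$\partial_x\phi_m\to f'(1)\ne0$, the second line gives
\[
R_m:=\frac{A_{11}}{A_{22}}
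=\frac{\tilde J_m\,\partial_x\phi_m}{J_m\,\partial_x\tilde\phi_m}\,
(1+O(\sigma^m)).
\]
In particular $R_m\to1$. On the other hand,
$A_m(\tau_m)=D\tilde\Psi_m\,A_{m+1}(\tau_{m+1})\,(D\Psi_m)^{-1}$, and the outer
factors are diagonal up to $O(\eta_m)$. Therefore
\[
R_m=(1+O(\eta_m))\prod_{k\ge m}
\frac{\partial_x\tilde\xi_k(\tilde\tau_{k+1})}{\partial_x\xi_k(\tau_{k+1})}.
\]
Comparing the two expressions for $R_m$ proves the Lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonrigid}]
Take the type from Proposition~\ref{prop:slow}. We use the coordinates
of~\cite{H}, which differ from ours by an affine map. Let $f_\nu$ be an analytic
family of unimodal maps through $f_0=f$, transverse to the stable manifold. For
$s=0,1$ consider
\[
F^{(s)}(x,y)=(f_\nu(x)-\varepsilon e^{sx}y,\ x).
\]
The renormalisation operator is built from compositions and the implicit
function theorem. It is therefore holomorphic on a complex neighbourhood of
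$F_*$, and its local stable manifold is a complex hypersurface. So there are
holomorphic functions $\nu=\nu_s(\varepsilon)$, vanishing at $0$, for which
$F^{(s)}$ lies on the stable manifold. For small $\varepsilon>0$ these maps are
infinitely renormalisable and form towers starting at height $0$.

For small complex $\varepsilon$ the renormalisations and scope maps stay close
to $F_*$ and $\Psi_*$, and converge to them uniformly. They depend
holomorphically on $\varepsilon$, and so do the points $z_n(\omega)$. The
average Jacobian $b=\varepsilon\exp(s\int x\,d\mu)$ is thus a holomorphic
coordinate near $\varepsilon=0$. We parametrise both families by $b$. By the
chain rule,
\[
G_m(\tau_m)=s\Bigl(\sum_{i<p^m}\pi_xF^i(\tau)-p^m\int x\,d\mu\Bigr)
+\log\frac{\det D\Psi_{0,m}(\tau_m)}{\det D\Psi_{0,m}(F_m\tau_m)}.
\]
It follows that $D_m(b)=\Theta_m^{(1)}(b)-\Theta_m^{(0)}(b)$ extends
holomorphically to a disc $\{|b|<2r\}$, with $|D_m|\le Cp^m$. Here $r$ can be
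taken arbitrarily small. At $b=0$ both maps equal $F_*$, so all terms cancel
except the one multiplied by $s$. By Proposition~\ref{prop:slow},
$|D_m(0)|\ge c\sigma_1^m$.

The functions $u_m=m^{-1}\log|D_m|$ are subharmonic and bounded above by a
constant $C$. Suppose that $h$ extends to a $C^1$ diffeomorphism for every
$b\in(0,r]$. By Lemma~\ref{lem:obstruction}, $\limsup u_m\le\log\sigma$ on
$(0,r]$. Let $\varpi_\epsilon$ be the harmonic measure at $0$ of the slit in the
domain $\{|b|<r\}\setminus[\epsilon,r)$. The sub-mean-value inequality and
Fatou's lemma give
\[
\log\sigma_1\le\limsup_{m\to\infty}u_m(0)
\le\varpi_\epsilon\log\sigma+(1-\varpi_\epsilon)\,C.
\]
As $\epsilon\to0$ we have $\varpi_\epsilon\to1$. This contradicts
$\sigma_1>\sigma$.
\end{proof}

\appendix
\section{Spectral Estimates for Period-Doubling}
We prove Proposition~\ref{prop:spec}. Write $\psi=\psi^0$, so that
$f(\psi(u))=\lambda u$ and $\psi^1(u)=\lambda u$. We work on $[\lambda,1]$. All
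the inequalities hold with room to spare, so they persist on nearby invariant
intervals. Displayed decimals are rounded, and the stated upper bounds allow
for the rounding.

\subsection{Numerical Data}
Lanford \cite[Table~1 and Remark~4.2]{Lan} gives a polynomial which
approximates $f$ to within $10^{-12}$ on $\{|x|^2\le2\}$. It begins
\begin{multline*}
1-1.52763300x^2+0.10481519x^4+0.02670567x^6-0.00352741x^8\\
+0.00008160x^{10}+0.00002529x^{12}-0.00000256x^{14}-0.00000010x^{16}+\cdots.
\end{multline*}
By the Cauchy estimates, the errors in the first four derivatives on $[-1,1]$
do not affect the digits below. We have $\lambda=-0.39954$, and with
$x_0=\psi(0)$:
\[
\begin{array}{c|ccc}
 & \psi(\lambda)=0.75892 & x_0=0.83237 & \psi(1)=1\\ \hline
f' & -2.0991 & -2.2449 & -2.5029\\
f'' & -2.1018 & -1.8628 & -1.1836\\
f''' & \phantom{-}3.0226 & \phantom{-}3.4903 & \phantom{-}4.6214
\end{array}
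\]
On $[\psi(\lambda),1]$ we have $6<f^{(4)}<7$. Hence $f',f'',f'''$ are monotone
there, and their bounds can be read from the table.

Evaluate the derivatives of $f$ at $\psi(u)$, and put $d=-f'$. Then
$\psi'=\sigma/d$ and $|\psi''|=\lambda^2|f''|/d^3$. Differentiation gives
\begin{align}
(Lg)''&=\lambda^2g''(\lambda u)+\psi'^2\,g''\circ\psi+\psi''\,g'\circ\psi,
\label{eq:L2}\\
(\LL v)'''&=\lambda^2v'''(\lambda u)+\psi'^2\,v'''\circ\psi
+6\,(c_0\,v\circ\psi-c_1\,v'\circ\psi),\label{eq:L3}
\end{align}
where
\[
c_0=\frac{\lambda^2}{6}\left(-\frac{f^{(4)}}{d^3}+\frac{4|f''|f'''}{d^4}
+\frac{3|f''|^3}{d^5}\right),\qquad
c_1=\frac{\lambda^2}{3}\left(\frac{f'''}{d^3}+\frac{3f''^2}{2d^4}\right).
\]
The table gives $\lambda^2+\psi'^2<0.196$ and $|\psi''|<0.037$, and also
\begin{equation}\label{eq:table}
\begin{array}{c|ccc}
\text{upper bound for} & |c_0| & |c_1| & |\psi-x_0|\\ \hline
u\le0 & 0.045 & 0.039 & 0.074\\
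u\ge0 & 0.036 & 0.033 & 0.168
\end{array}
\end{equation}
The lower-order terms in~\eqref{eq:L2} and~\eqref{eq:L3} are compact. So both
operators have essential spectral radius at most $0.196$, and it suffices to
consider eigenvalues.

\subsection{The Operator $L$}
Constants are eigenfunctions with eigenvalue $2$. Suppose $Lg=\zeta g$ modulo
constants, with $|\zeta|\ge\sigma$. Let $M=\sup|g''|$ and $q=\psi'(0)=0.1780$.
Differentiating at $0$ gives
\[
(\zeta-\lambda-q)\,g'(x_0)=(\zeta-\lambda)\,(g'(x_0)-g'(0)).
\]
Since $|\lambda+q|=\sigma-q$, we have $|\zeta-\lambda-q|\ge q$, and so
$|\zeta-\lambda|\le2|\zeta-\lambda-q|$. Hence $|g'(x_0)|\le2x_0M$ and
$|g'\circ\psi|\le1.84M$. Then~\eqref{eq:L2} gives $\sigma M\le(0.196+0.069)M$.
So $M=0$ and $g$ is constant.

\subsection{The Operator $\LL$}
For $t\in[0,1]$ define $\LL_tv$ to have the same $2$-jet at $0$ as $\LL v$, and
third derivative given by~\eqref{eq:L3} with the last term multiplied by $t$.
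We show that no $\LL_t$ has an eigenvalue with $|\zeta|=\sigma$.

Suppose $\LL_tv=\zeta v$ with $|\zeta|=\sigma$. Put $M=\sup|v'''|/6$ and
$a_i=x_0^iv^{(i)}(x_0)/i!$ for $i=0,1,2$. Let $E_0,E_1,E_2$ be the integrals of
$x_0^3v'''(x_0s)/6$ over $s\in[0,1]$ against the probability densities
$3(1-s)^2$, $6s(1-s)$ and $3s^2$. Then $|E_i|\le x_0^3M$, and Taylor's formula
gives
\begin{gather*}
v(0)=a_0-a_1+a_2-E_2,\qquad x_0v'(0)=a_1-2a_2+E_1+2E_2,\\
x_0^2v''(0)/2=a_2-E_0-E_1-E_2.
\end{gather*}
The $2$-jet at $0$ of the eigenvalue equation therefore reads
\begin{align*}
(\zeta+2.5029)(a_0-a_1+a_2-E_2)&=5.6188\,a_0,\\
(\zeta-1)(a_1-2a_2+E_1+2E_2)&=0.6907\,a_0+a_1,\\
(\zeta+0.3995)(a_2-E_0-E_1-E_2)&=-0.1383\,a_0+0.0615\,a_1+0.1780\,a_2.
\end{align*}
The determinant of this system is
\[
\Delta=(\zeta-4.653)(\zeta-1.063)(\zeta+0.146),
\]
and Cramer's rule gives
\begin{align*}
\Delta a_0={}&(\zeta+2.503)\bigl[\zeta(\zeta+0.400)E_0
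+1.239(\zeta+0.129)E_1+0.178\,\zeta E_2\bigr],\\
\Delta a_1={}&2(\zeta-3.881)(\zeta-0.580)\bigl[(\zeta+0.400)E_0+0.178E_2\bigr]\\
&+(\zeta-4.296)(\zeta-0.331)(\zeta+0.536)E_1,\\
\Delta a_2={}&(\zeta-4.885)(\zeta-0.922)(\zeta+0.400)E_0\\
&+(\zeta-4.712)(\zeta-0.912)(\zeta+0.294)E_1\\
&+(\zeta-4.661)(\zeta-1.043)(\zeta+0.313)E_2.
\end{align*}
Pair the linear factors of each numerator with those of $\Delta$. On the circle
$|\zeta|=\sigma$, a real M\"obius map attains its maximum modulus at
$\zeta=\pm\sigma$. Evaluating there, we obtain
\begin{align*}
|a_0|&\le0.69\,(0.89+2.00+0.43)\,x_0^3M,\\
|a_1|&\le(1.67+0.80+0.80)\,x_0^3M,\\
|a_2|&\le(1.41+1.17+1.30)\,x_0^3M.
\end{align*}
Hence
\[
|v(x_0)|\le1.35M,\qquad |v'(x_0)|\le2.3M,\qquad |v''(x_0)|/2\le3.3M.
\]
By Taylor's formula and~\eqref{eq:table}, the pair
$(|v\circ\psi|,|v'\circ\psi|)$ is at most $(1.54,2.81)M$ for $u\le0$, and at
most $(1.84,3.50)M$ for $u\ge0$. In both cases
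$|c_0\,v\circ\psi-c_1\,v'\circ\psi|\le0.19M$. Therefore
$\sigma M\le(0.196+0.19)M$. Since $\sigma>0.399$, we conclude that $M=0$. Then
all the $a_i$ vanish, and $v=0$.

It follows that the number of eigenvalues of $\LL_t$ outside the circle
$|\zeta|=\sigma$, counted with multiplicity, does not depend on $t$. The
operator $\LL_0$ preserves the quadratic polynomials, where its characteristic
polynomial is $\Delta$, and has norm at most $0.196$ on the quotient. So this
number is two. The operator $\LL=\LL_1$ has the eigenvalue $1$, with
eigenfunction given by $v(f(x))=f(x)-xf'(x)$. Modulo this eigenfunction it is
the derivative of the period-doubling operator on even maps, so it also has the
expanding Feigenbaum eigenvalue $4.669\ldots$~\cite{Lan}. These are therefore
the only points of its spectrum with $|\zeta|\ge\sigma$. This proves
Proposition~\ref{prop:spec}.\qed

\begin{thebibliography}{99}
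\bibitem{dCLM} A.~de~Carvalho, M.~Lyubich and M.~Martens, \emph{Renormalization
in the H\'enon family, I: universality but non-rigidity}, J. Stat. Phys.
\textbf{121} (2005), 611--669.

\bibitem{CCR} F.~Christiansen, P.~Cvitanovi\'c and H.~H.~Rugh, \emph{The
spectrum of the period-doubling operator in terms of cycles}, J. Phys. A
\textbf{23} (1990), L713--L717.

\bibitem{DH} A.~Douady and J.~H.~Hubbard, \emph{On the dynamics of
polynomial-like mappings}, Ann. Sci. \'Ecole Norm. Sup. \textbf{18} (1985),
287--343.

\bibitem{EEW} J.-P.~Eckmann, H.~Epstein and P.~Wittwer, \emph{Fixed points of
Feigenbaum's type for the equation $f^p(\lambda x)\equiv\lambda f(x)$}, Comm.
Math. Phys. \textbf{93} (1984), 495--516.

\bibitem{GJM} D.~Gaidashev, T.~Johnson and M.~Martens, \emph{Rigidity for
infinitely renormalizable area-preserving maps}, Duke Math. J. \textbf{165}
(2016), 129--159.

\bibitem{H} P.~E.~Hazard, \emph{H\'enon-like maps with arbitrary stationary
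combinatorics}, Ergodic Theory Dynam. Systems \textbf{31} (2011), 1391--1443;
arXiv:1002.4186.

\bibitem{HLM} P.~E.~Hazard, M.~Lyubich and M.~Martens, \emph{Renormalisable
H\'enon-like maps and unbounded geometry}, arXiv:1002.3942.

\bibitem{JMS} Y.~Jiang, T.~Morita and D.~Sullivan, \emph{Expanding direction of
the period doubling operator}, Comm. Math. Phys. \textbf{144} (1992), 509--520.

\bibitem{Lan} O.~E.~Lanford~III, \emph{A computer-assisted proof of the
Feigenbaum conjectures}, Bull. Amer. Math. Soc. \textbf{6} (1982), 427--434.

\bibitem{LvS} G.~Levin and S.~van~Strien, \emph{Local connectivity of the Julia
set of real polynomials}, Ann. of Math. \textbf{147} (1998), 471--541.

\bibitem{LM} M.~Lyubich and M.~Martens, \emph{Probabilistic universality in
two-dimensional dynamics}, arXiv:1106.5067.

\bibitem{LY} M.~Lyubich and M.~Yampolsky, \emph{Dynamics of quadratic
polynomials: complex bounds for real maps}, Ann. Inst. Fourier \textbf{47}
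(1997), 1219--1255.

\bibitem{dMvS} W.~de~Melo and S.~van~Strien, \emph{One-Dimensional Dynamics},
Springer, 1993.

\bibitem{Nam} Y.~W.~Nam, \emph{Invariant space under H\'enon renormalization:
intrinsic geometry of Cantor attractor}, arXiv:1408.4619.

\bibitem{PR} A.~A.~Pinto and D.~A.~Rand, \emph{Global phase space universality,
smooth conjugacies and renormalisation. II. The $C^{k+\alpha}$ case using rapid
convergence of Markov families}, Nonlinearity \textbf{5} (1992), 49--79.

\bibitem{St} E.~M.~Stein, \emph{Singular Integrals and Differentiability
Properties of Functions}, Princeton University Press, 1970.

\bibitem{Yang} J.~Yang, \emph{On regular H\'enon-like renormalization},
arXiv:2411.08317.
\end{thebibliography}

\end{document}
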